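\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\bits}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\defect}{\mathsf{def}}
\newcommand{\grk}{\mathsf{grk}}
\newcommand{\cl}{\mathsf{cl}}
\newcommand{\Steer}{\mathsf{Steer}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\co}[1]{\overline{#1}}

\title{Polynomial-time learning of bounded-width read-once branching programs in unknown order via low-rank cuts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
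\maketitle

\begin{abstract}
We show that a function computed by a read-once oblivious branching program of width $w$, which reads its $n$ variables in an unknown order, can be learned from membership queries to error $\eps$ under the uniform distribution in time $(n/\eps)^{\Oh_w(1)}$.
To our knowledge, polynomial time was previously achieved only when the order is given, for width two, and for restricted subclasses.
The algorithm also works when the variables are arranged in an unknown tree, so it learns Boolean circuits of bounded treewidth in polynomial time. It extends to all product distributions.

The learner is built on an algorithm that finds a balanced partition of the variables whose communication matrix is $\eps$-close to a matrix of rank at most $w$.
The analysis rests on a dimension-free concentration property: if a subset of the hypercube has width at most $w$ and density at least $\eta$, then all but an $\eta$ fraction of the points are within Hamming distance $\Oh_w(\log(1/\eta))$ of it.
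\end{abstract}

\tableofcontents
\newpage

\section{Introduction}
\label{sec:intro}

Functions that can be evaluated by reading each input bit once, while remembering only a bounded amount of information, are basic objects in learning theory, pseudorandomness, and knowledge compilation.
If the bits are read in a known order, such functions are essentially finite automata, and learning them with queries is classical~\cite{Ang87,GG95}.
Much less is known when the order is hidden, the obstacle being that a function of constant width in one order may need exponential width in another.

We use a definition of width that covers both orders and trees.
Let $V$ be a set of $n$ variables and $f\colon\bits^V\to\bits$.
For $X\subseteq V$ we write $\co X=V\setminus X$, and we let $M_f(X)$ be the matrix with rows $x\in\bits^X$, columns $y\in\bits^{\co X}$, and entries $f(x,y)$.
A \emph{vtree} is a rooted binary tree with leaf set $V$, and a \emph{cluster} is the set of leaves below one of its nodes.
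The width of $f$ with respect to a vtree is the largest number of distinct rows of $M_f(X)$ over all clusters $X$. The \emph{width} of $f$ is the minimum of this number over all vtrees.
This is the \emph{factor width} of Bova and Szeider~\cite{BS17}.
A read-once oblivious branching program (ROBP) with at most $w\ge2$ states per layer computes a function of width at most $w$, as shown by the vtree whose clusters are the singletons and the prefixes of the reading order.

We prove that functions of bounded width can be learned in polynomial time with no knowledge of the vtree.
The learner has \emph{query access} to $f$, that is, it may ask for the value of $f$ at any point.
Subscripts in the $\Oh$-notation list the parameters on which the hidden constant depends.

\begin{theorem}
\label{thm:main}
There is a randomized algorithm that, given $w\ge 2$, $\eps\in(0,1/2]$, and query access to a function $f\colon\bits^n\to\bits$ of width at most $w$, runs in time $(n/\eps)^{\Oh_w(1)}$ and with probability at least $1-\eps$ outputs a formula that differs from $f$ on at most an $\eps$ fraction of the inputs.
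The formula has depth $\Oh(\log n)$ and consists of $n^{\Oh(\log w)}$ gates of fan-in at most $2w$.
\end{theorem}

In particular, for every fixed $w$, width-$w$ ROBPs in an unknown order are learnable with membership queries under the uniform distribution in polynomial time.
We know of no earlier such algorithm even for $w=3$.
The read-once assumption is needed: polynomial-length branching programs of width five compute all of $\mathsf{NC}^1$~\cite{Bar89}, which under cryptographic assumptions cannot be learned in this model~\cite{Kha93}.

\paragraph{Functions of bounded width.}
Besides ROBPs, which are the layered form of ordered binary decision diagrams (OBDDs), the definition covers read-once formulas whose gates have bounded fan-in and whose wires carry values from an arbitrary fixed finite set.
It also covers bounded-width sentential decision diagrams~\cite{Dar11,BS17} and tree decision diagrams~\cite{CCM26}.

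Another source of examples is treewidth.
Consider circuits with negations and with AND and OR gates of unbounded fan-in, in which every variable labels one input gate.
Building on Jha and Suciu~\cite{JS12}, Bova and Szeider~\cite[Section~3.1]{BS17} proved that if the underlying graph of such a circuit has treewidth at most $k$, then the width of the computed function is bounded by a computable function of $k$.
Together with a short reduction from product distributions to the uniform one, this gives the following.

\begin{corollary}
\label{cor:tw}
For every fixed $k$, circuits of treewidth at most $k$ and ROBPs of width at most $k$ in an unknown order can be learned with membership queries in polynomial time under any given product distribution.
\end{corollary}

\paragraph{Learning branching programs and read-once formulas.}
Gavald\`a and Guijarro~\cite{GG95} adapted Angluin's algorithm~\cite{Ang87} to OBDDs in a given order.
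Algorithms based on multiplicity automata~\cite{BBB00} and on prefix covers~\cite{GKM12} handle larger classes, but their running time also depends on the complexity of the target in the order used by the learner.

Without the order, width two was treated by Erg\"un, Kumar, and Rubinfeld~\cite{EKR95}, by Bshouty, Tamon, and Wilson~\cite{BTW98}, and by Nakamura~\cite{Nak00}. Nakamura also showed that proper equivalence queries alone do not suffice for width three.
Bergadano, Bshouty, Tamon, and Varricchio~\cite{BBTV97} learned permutation programs of width three and even permutation programs of width four.
An unknown tree can be recovered for read-once formulas with Boolean wires~\cite{AHK93,Sch94,BHH95}, where one bit passes through each edge of the tree.
Table~\ref{tab:history} summarizes these results. Many of them learn the target exactly, which is a stronger guarantee than ours.
Fourier methods~\cite{KM93} do not apply to bounded width in general, since the inner product function has width at most four and a flat spectrum.

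An unknown order is also a well-studied difficulty in pseudorandomness, where generators with polylogarithmic seed length are known~\cite{CHRT18,FK18}.
For the algebraic analogue of ROBPs, Bhargava, Dutta, Ghosh, and Tengse~\cite{BDGT24} asked whether one can learn without being told the order.
They showed that finding an optimal order is NP-hard when the width is part of the input, and they gave an algorithm for generic instances.

\begin{table}[t]
\centering
\small
\begin{tabular}{|l|l|c|l|}
\hline
Reference & Target & Order or tree & Guarantee\\ \hline
\cite{Ang87,GG95} & ROBPs of polynomial width & given & exact\\
\cite{GKM12} & functions with small prefix covers & given & product distributions\\
\cite{Nak00} & OBDDs of width $2$ & unknown & exact\\
\cite{BBTV97} & permutation programs of width $3$ & unknown & exact\\
\cite{AHK93,BHH95} & Boolean read-once formulas & unknown & exact\\
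This paper & all functions of constant width & unknown & product distributions\\ \hline
\end{tabular}
\caption{Polynomial-time query learning of branching programs and related classes. The exact algorithms use equivalence queries.}
\label{tab:history}
\end{table}

\paragraph{Low-rank cuts.}
Every vtree has a cluster $X$ that contains between one third and two thirds of the variables, and $M_f(X)$ has rank at most $w$.
This cluster need not be identifiable from few queries, because it may be distinguished from other sets only by very rare inputs.
Most of the paper is devoted to finding a set that is almost as good.

\begin{theorem}
\label{thm:cut}
There is a randomized algorithm that, given $w\ge2$, $\eps\in(0,1/2]$, and query access to a function $f$ of width at most $w$ on $n\ge2$ variables, runs in time $(n/\eps)^{\Oh_w(1)}$ and with probability at least $1-\eps$ outputs a set $Y$ with $n/3\le|Y|\le2n/3$ such that $M_f(Y)$ differs from a matrix of rank at most $w$ in at most an $\eps$ fraction of its entries.
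\end{theorem}

The algorithm collects evidence about $f$ at many different points of the hypercube and has to bring it together in one subcube of logarithmic dimension.
This is possible because of the following property, which we prove in an algorithmic form.
The width of a subset of the hypercube is the width of its indicator function.

\begin{theorem}
\label{thm:conc}
Let $\eta\in(0,1/2]$, and let $E\subseteq\bits^n$ have width at most $w$ and density at least $\eta$.
Then all but an $\eta$ fraction of the points of $\bits^n$ are within Hamming distance $\Oh_w(\log(1/\eta))$ of $E$.
\end{theorem}

The bound does not depend on $n$, and subcubes show that it is tight up to the constant.
For arbitrary sets the distance can be of order $\sqrt{n\log(1/\eta)}$, as Hamming balls show.

\paragraph{Organization.}
Section~\ref{sec:overview} outlines the proofs and Section~\ref{sec:prelim} fixes notation.
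Section~\ref{sec:steering} proves Theorem~\ref{thm:conc}.
Section~\ref{sec:rank} develops tools for matrices of approximately low rank, and Section~\ref{sec:cuts} uses them to prove Theorem~\ref{thm:cut}.
Theorem~\ref{thm:main} and Corollary~\ref{cor:tw} follow in Section~\ref{sec:learning}, and Section~\ref{sec:concl} lists open questions.

\section{Overview}
\label{sec:overview}

Theorem~\ref{thm:main} follows from Theorem~\ref{thm:cut} by divide and conquer.
A matrix of rank $w$ is determined by $w$ of its rows and $w$ of its columns.
In our case these are restrictions of $f$ to at most $2n/3$ variables. They again have width at most $w$ and can be learned recursively.
We therefore concentrate on finding the cut.

\subsection{Implications and certificates}

Let $X$ be a balanced cluster of the unknown vtree.
Imagine first that we could evaluate the multilinear extension of $f$.
For disjoint sets $A$ and $B$, consider the matrix of $f$ between $A$ and $B$ in which all other variables are indeterminates.
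If $A\subseteq X\subseteq\co B$, then its rank $\rho$ is at most $w$.

Now take a candidate $Y$ with $A\subseteq Y\subseteq\co B$.
We show that if $M_f(Y)$ has rank above $\rho$, then there are $i\in Y$ and $j\notin Y$ such that the pair $(A\cup\{i\},B\cup\{j\})$ already has rank above $\rho$ (Lemma~\ref{lem:increment}).
There are two possibilities.
If $i\in X$ and $j\notin X$, we have a better pair, and this can happen at most $w$ times in succession.
Otherwise we have learned the implication ``if $i\in X$ then $j\in X$'', which excludes $Y$.
There are fewer than $n^2$ implications, so trying both possibilities gives a search tree of size $n^{\Oh(w)}$.
Describing low-rank cuts as closed sets of a digraph, after guessing a few elements, is an idea known for the cut-rank function of graphs~\cite{BPP25} and for connectivity functions~\cite{OS06x}.

With Boolean queries, an evaluation with $d$ indeterminates costs $2^d$ queries.
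We can thus work only in subcubes of dimension $\Oh_w(\log(n/\eps))$.
A single such subcube has to show both that $(A,B)$ has rank at least $\rho$ and that $Y$ has high rank.
For the first task we keep a \emph{certificate}: a procedure that takes a random point $p$ and, with inverse polynomial probability, finds a suitable small subcube through $p$.
For the second task we need a procedure that succeeds for nearly all $p$, so that the two succeed together.

\subsection{Steering}

Let $E$ be a dense set of bounded width and $p$ a random point.
We look for a small subcube through $p$ that meets $E$, and we call this \emph{steering} $E$ to $p$.
We repeatedly choose the variable that is least biased on $E$ and fix it to its value in $p$.
If this bias is $a$, the density of $E$ is multiplied by $1\pm a$, so its logarithm drops by about $a^2/2$ on average.

If $E$ has density $e^{-L}$ and $N$ variables remain, a general bound gives a variable with $a^2=\Oh(L/N)$.
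This is not enough, because the harmonic series diverges.
For bounded width we improve the bound to $\Oh((L/N)^{1+c})$ with $c=c(w)>0$.
The total loss is then small until $\Oh_w(L)$ variables remain.
The saving comes from the fact that a variable with boundedly many values cannot predict a Gaussian well, applied at every scale of the vtree.

\subsection{One-sided and two-sided witnesses}

Suppose $M_f(Y)$ is far from having rank $w$, so that a random $(w+1)\times(w+1)$ submatrix is nonsingular with noticeable probability.
With the rows of the submatrix fixed, the assignments that can replace a given column form a dense set of bounded width.
Hence we can steer all columns to $p$.
The rows stay far from $p$, so this \emph{one-sided} witness is useful only under the assumption $Y\subseteq X$.
It yields an implication when $Y$ is the set of consequences of a single variable.

To steer the rows as well, we must deal with a dependence: the steered rows depend on the old columns, which may then be atypical for them.
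We can rule this out when $M_f(Y)$ is very close to a matrix with boundedly many distinct columns.
Once the one-sided witnesses are exhausted, this holds for every set generated by $w+1$ variables, and such sets then have \emph{two-sided} witnesses.
Finally, a locality lemma (Lemma~\ref{lem:local}) shows that no other sets need to be tested.

\section{Preliminaries}
\label{sec:prelim}

We write $[k]=\{1,\dots,k\}$, and we always assume $w\ge2$.
Ranks are taken over $\mathbb{Q}$ or over a field of rational functions over $\mathbb{Q}$.
Random points are uniform unless stated otherwise.
All constants that depend on $w$ are computable from $w$.

\paragraph{The hypercube.}
The density of $E\subseteq\bits^V$ is $\mu(E)=|E|/2^{|V|}$.
The \emph{distance} between two functions is the density of the set on which they differ.
For $p\in\bits^V$ and $J\subseteq V$, the subcube $Q(p,J)$ consists of the points that agree with $p$ outside $J$.
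We write $p|_X$ and $Q|_X$ for projections to $X\subseteq V$.

\begin{observation}
\label{obs:light}
If a hypercube is partitioned into at most $M$ classes, then a random point lies in a class of density less than $\eta$ with probability at most $M\eta$.
\end{observation}

\paragraph{Vtrees.}
The following closure properties will be used throughout.

\begin{lemma}
\label{lem:basic}
Let $f\colon\bits^V\to\bits$ have width at most $w$ with respect to a vtree $T$, and let $n=|V|$.
\begin{enumerate}
\item If $\emptyset\ne X\subseteq V$ and $y^1,\dots,y^m\in\bits^{\co X}$, then every Boolean combination of the restrictions $f(\cdot,y^1),\dots,f(\cdot,y^m)$ has width at most $w^m$.
\item If $n\ge2$, then $T$ has a cluster $X$ with $n/3\le|X|\le2n/3$.
\end{enumerate}
\end{lemma}
\begin{proof}
The nonempty sets $C\cap X$, for clusters $C$ of $T$, are the clusters of a vtree on $X$.
The matrix of $f(\cdot,y^b)$ for $C\cap X$ is a submatrix of $M_f(C)$, so it has at most $w$ distinct rows.
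A row of the combination is determined by the $m$ corresponding rows of the restrictions.
For the second item, descend from the root to the larger child until the cluster has size at most $2n/3$.
\end{proof}

\paragraph{Pieces and types.}
A \emph{piece} of a vtree is a cluster or a set $X\setminus X'$ for clusters $X'\subsetneq X$.
These are the tree and context factors of Boja\'nczyk and Pilipczuk~\cite{BP22}.
Korhonen and Soko{\l}owski~\cite{KS24} cut rank decompositions into many such factors in order to use their small interfaces, and we treat vtrees similarly.
The next lemma is a standard fact about trees. We include a proof in Appendix~\ref{app:pieces}.

\begin{lemma}
\label{lem:pieces}
Let $F$ be a piece and $t$ a real number with $1\le t\le|F|$.
Then $F$ can be partitioned into at most $12|F|/t$ pieces, each of size at most $t$.
\end{lemma}

For $F\subseteq V$, the \emph{type} of $x\in\bits^F$ is its row in $M_f(F)$.

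\begin{lemma}
\label{lem:types}
If $F$ is the disjoint union of $F_1,\dots,F_r$, then the type of $x\in\bits^F$ is determined by the types of $x|_{F_1},\dots,x|_{F_r}$.
If $f$ has width at most $w$ with respect to a vtree, then each piece of this vtree has at most $w^w$ types.
\end{lemma}
\begin{proof}
Replacing $x|_{F_b}$ by an assignment of the same type never changes the value of $f$, and we can do this for one $b$ at a time. This proves the first statement.
A cluster has at most $w$ types.
An assignment to $X\setminus X'$ induces a map from the types of $X'$ to the types of $X$, and this map determines its type.
\end{proof}

\paragraph{Probability.}
To \emph{estimate} a probability means to take an empirical average. By Hoeffding's inequality, additive error $\alpha$ with failure probability $\delta$ needs $\Oh(\alpha^{-2}\log(1/\delta))$ trials.
We also use the Berry--Esseen theorem in the following form.

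\begin{lemma}[see \cite{She10}]
\label{lem:be}
Let $Z_1,\dots,Z_r$ be independent random variables with mean zero and total variance $\sigma^2>0$.
The distribution function of $\sigma^{-1}\sum_bZ_b$ differs from the standard normal one by at most $\sigma^{-3}\sum_b\Ex|Z_b|^3$ at every point.
\end{lemma}

\section{Steering}
\label{sec:steering}

In this section we show that a dense set of bounded width has a variable of very small bias, and we derive the steering algorithm from this.
For ROBPs, polylogarithmic bounds on the sum of the first-level Fourier coefficients are known~\cite{SVW17,CHRT18}.
We need only a power saving, but it must hold for trees and relative to the density of the set.

\subsection{Predicting a sum from a type}

\begin{lemma}
\label{lem:variance}
For every $w$ there is $c\in(0,1/4]$ with the following property.
Let $f$ have width at most $w$ with respect to a vtree $T$, let $x$ be a random point, and let $\chi_i=\pm(-1)^{x_i}$ with arbitrary fixed signs.
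For a piece $F$ of $T$, define
\[G_F=\Ex\Big[\sum_{i\in F}\chi_i\ \Big|\ \text{the type of }x|_F\Big].\]
Then $\Ex G_F^2\le2|F|^{1-c}$.
\end{lemma}
\begin{proof}
Let $W=w^w$, $\gamma=1/(32W^2)$, and $d=(16W)^4$.
Choose $c\in(0,1/4]$ with $(12d)^c\le1+\gamma$, and put $\Lambda_F=2|F|^{1-c}$.
We prove by induction on $|F|$ that
\[\Ex G_F^2\le\Lambda_F\qquad\text{and}\qquad\Ex G_F^4\le4\Lambda_F^2.\]
If $|F|\le d$, then $|F|\le\Lambda_F$, and Jensen's inequality gives $\Ex G_F^2\le|F|$ and $\Ex G_F^4\le3|F|^2$.

Let $|F|>d$. By Lemma~\ref{lem:pieces}, partition $F$ into pieces $F_1,\dots,F_r$ of size at most $|F|/d$, where $r\le12d$.
The variables $Z_b=G_{F_b}$ are independent and have mean zero.
Put $Z=\sum_bZ_b$ and $\sigma^2=\Ex Z^2$.
Then $Z$ is the conditional expectation of $\sum_{i\in F}\chi_i$ given the types of all $x|_{F_b}$.
By Lemma~\ref{lem:types}, $G_F$ is therefore the conditional expectation of $Z$ given the type of $x|_F$, and it takes at most $W$ values.
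The induction hypothesis gives
\begin{align*}
\sigma^2&\le2\sum_b|F_b|^{1-c}\le r^c\Lambda_F\le(1+\gamma)\Lambda_F,\\
\sum_b\Ex Z_b^4&\le16\sum_b|F_b|^{2-2c}\le16(|F|/d)^{1-2c}|F|\le\frac{4\Lambda_F^2}{\sqrt d}=\frac{\Lambda_F^2}{64W^2}.
\end{align*}
Hence $\Ex G_F^4\le\Ex Z^4\le3\sigma^4+\sum_b\Ex Z_b^4\le4\Lambda_F^2$.

We turn to the second moment. Since $\Ex G_F^2\le\sigma^2$, we may assume $\sigma^2>\Lambda_F$.
By Cauchy--Schwarz,
\[\sigma^{-3}\sum_b\Ex|Z_b|^3\le\sigma^{-2}\Big(\sum_b\Ex Z_b^4\Big)^{1/2}\le\frac1{8W}.\]
The standard normal density is below $1/2$, so Lemma~\ref{lem:be} shows that for every real $u$,
\[\Pr\Big[|Z-u|\le\frac{\sigma}{4W}\Big]\le\frac1{4W}+\frac2{8W}=\frac1{2W}.\]
Summing over the values of $G_F$, we see that $|Z-G_F|>\sigma/(4W)$ with probability at least $1/2$.
Thus $\Ex(Z-G_F)^2\ge\gamma\sigma^2$, and
\[\Ex G_F^2=\sigma^2-\Ex(Z-G_F)^2\le(1-\gamma)(1+\gamma)\Lambda_F\le\Lambda_F.\qedhere\]
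\end{proof}

\subsection{Biases of dense sets}

The \emph{bias} of a variable $i$ on a nonempty set $E$ is $|\Ex[(-1)^{x_i}\mid x\in E]|$.
The next proof uses subadditivity of entropy as in the entropic proof of Chang's inequality~\cite{IMR14}, with pieces in place of single variables.

\begin{lemma}
\label{lem:bias}
For every $w$ there is $c\in(0,1/4]$ with the following property.
Let $1\le L\le N$, and let $E\subseteq\bits^N$ have width at most $w$ and density at least $e^{-L}$.
Then the average bias of a variable on $E$ is at most $14(L/N)^{1/2+c}$.
\end{lemma}
\begin{proof}
Let $c_0$ be the constant of Lemma~\ref{lem:variance}, which we apply to the indicator function of $E$.
Choose the signs so that $\Ex[\chi_i\mid x\in E]$ equals the bias $a_i$ of $i$.
Put $t=(N/L)^{1/4}$, and partition the variables into at most $12N/t$ pieces of size at most $t$.

For a piece $F$ of this partition, let $\phi_F=\Pr[x\in E\mid x|_F]/\mu(E)$.
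This is a function of the type of $x|_F$, and it has mean $1$.
Let $\psi(u)=u\ln u-u+1$ and $\kappa_F=\Ex\,\psi(\phi_F)$.
If $z$ is uniform on $E$ and $H$ denotes entropy in nats, then $\kappa_F=|F|\ln2-H(z|_F)$.
By subadditivity, $\sum_F\kappa_F\le N\ln2-H(z)\le L$.

We have $\psi(u)\ge(u-1)^2/4$ on $[0,2]$, since $\psi(1)=\psi'(1)=0$ and $\psi''\ge1/2$ there.
By convexity, $\psi(u)\ge(u-1)/4$ for $u\ge2$.
Using $\Ex G_F=0$ and $|G_F|\le t$, and splitting according to whether $\phi_F\le2$, we get
\[\sum_{i\in F}a_i=\Ex[\phi_FG_F]=\Ex[(\phi_F-1)G_F]\le2\sqrt{\kappa_F}\cdot\sqrt{2t^{1-c_0}}+4\kappa_Ft.\]
We sum over the pieces and apply Cauchy--Schwarz:
\[\sum_ia_i\le2\sqrt{24LNt^{-c_0}}+4Lt\le10N(L/N)^{1/2+c_0/8}+4N(L/N)^{3/4}.\]
The lemma follows with $c=c_0/8$.
\end{proof}

\subsection{The steering algorithm}

Theorem~\ref{thm:conc} is the case $m=1$ of the second item below.

\begin{lemma}
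\label{lem:steer}
For all $m$ and $w$ there are a constant $D$ and a randomized algorithm $\Steer$ as follows.
It is given $\eta\in(0,1/2]$, query access to sets $E_1,\dots,E_m\subseteq\bits^U$, and a point $p\in\bits^U$.
It runs in time $(|U|/\eta)^{\Oh_{m,w}(1)}$ and returns $J\subseteq U$ with $2^{|J|}\le\eta^{-D}$.
When $p$ is random, the following hold.
\begin{enumerate}
\item For every fixed $Z\subseteq\bits^U$, the subcube $Q(p,J)$ meets $Z$ with probability at most $\eta^{-D}\mu(Z)$.
\item If every $E_s$ has width at most $w$ and density at least $\eta$, then $Q(p,J)$ meets all of $E_1,\dots,E_m$ with probability at least $1-\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $c$ be the constant of Lemma~\ref{lem:bias}, and choose $C\ge1$ with $256m^2C^{-2c}/(2c)\le1/4$.
Put
\[L=2\ln(2m/\eta^2),\qquad N_0=\lceil CL\rceil,\qquad b_N=256m^2(L/N)^{1+2c}.\]
Then $b_N\le1/2$ for $N>N_0$, and comparison with an integral gives $\sum_{N>N_0}b_N\le L/4$.

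The algorithm starts with $J=U$ and repeats the following step while $|J|>N_0$.
By sampling points of $Q(p,J)$, it estimates the bias $a_{s,i}$ of each $i\in J$ on each set $E_s\cap Q(p,J)$.
It then removes from $J$ a variable $i$ with the smallest estimate of $\sum_sa_{s,i}$, and only now reads the bit $p_i$.
Let $v_s$ denote the density of $E_s$ within the current subcube.
A fixed number of samples, polynomial in $m$, $|U|$, and $e^L$, ensures that if all $v_s\ge e^{-L}$, then all estimates of the step have error at most $1/|U|$, except with probability $\eta/(2|U|)$.
If no sample lies in $E_s$, the estimates for $E_s$ are set to zero.
The bounds on the running time and on $|J|$ follow.

For fixed coins, the algorithm is a decision tree reading $p$, and $Q(p,J)$ is the leaf that contains $p$.
The leaves partition the hypercube, so at most $|Z|$ of them meet $Z$, and each has at most $\eta^{-D}$ points.
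This proves the first item.

For the second item, stop the process as soon as some $v_s<e^{-L}$ or some estimate has error above $1/|U|$.
The latter is the reason for stopping with probability at most $\eta/2$.
Consider a step with $|J|=N$ at which we have not stopped.
By Lemma~\ref{lem:basic}, the sets $E_s$ restricted to the current subcube have width at most $w$.
By Lemma~\ref{lem:bias}, the chosen variable satisfies
\[\sum_sa_{s,i}\le14m(L/N)^{1/2+c}+2m/|U|\le16m(L/N)^{1/2+c},\]
so $a_{s,i}^2\le b_N$ for every $s$.
The bit $p_i$ is uniform and independent of the history.
Thus $v_s$ is multiplied by $1+a_{s,i}$ or $1-a_{s,i}$ with equal probability, and in expectation $1/v_s$ is multiplied by $1/(1-a_{s,i}^2)\le e^{2b_N}$.
At the end of the stopped process we therefore have $\Ex\sum_s1/v_s\le(m/\eta)e^{L/2}$.
By Markov's inequality, some $v_s$ falls below $e^{-L}$ with probability at most $(m/\eta)e^{-L/2}=\eta/2$.
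If the process is never stopped, then all $v_s$ are positive in the final subcube.
\end{proof}

\section{Approximate rank}
\label{sec:rank}

In this section and the next, $f\colon\bits^V\to\bits$ has width at most $w$, $n=|V|\ge2$, and
\[K=w+1.\]
We use $\Steer$ for $K$ sets of width at most $w^K$, and $D$ denotes the corresponding constant of Lemma~\ref{lem:steer}.

\subsection{Defect and skeletons}

A \emph{sample} for $Y\subseteq V$ consists of independent random points $x^1,\dots,x^K\in\bits^Y$ and $y^1,\dots,y^K\in\bits^{\co Y}$.
It is \emph{nonsingular} if the matrix $(f(x^a,y^b))_{a,b\in[K]}$ is.
The \emph{defect} $\defect(Y)$ is the probability that a sample for $Y$ is nonsingular.
It can be estimated with queries, and $\defect(\emptyset)=\defect(V)=0$.

Let $0\le k\le w$, and let $x^1,\dots,x^k$ and $y^1,\dots,y^k$ be rows and columns of $M_f(Y)$ that form an invertible matrix $M$.
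They define the \emph{skeleton}
\[g(x,y)=\big(f(x,y^1),\dots,f(x,y^k)\big)\,M^{-1}\,\big(f(x^1,y),\dots,f(x^k,y)\big)^{\mathsf T},\]
where $g=0$ if $k=0$.
The matrix $M_g(Y)$ has rank at most $w$ and at most $2^w$ distinct rows.
Skeletons are a standard tool of matrix approximation~\cite{GTZ97}, and the next lemma is a version of the usual argument for testing rank by random submatrices~\cite{KS03}.

\begin{lemma}
\label{lem:skeleton}
Let $\eps\in(0,1/2]$ and $\defect(Y)\le\eps^K$.
Then some skeleton for $Y$ is at distance at most $\eps$ from $f$.
A skeleton at distance at most $4\eps$ can be found in time $(n/\eps)^{\Oh_w(1)}$ with probability at least $1-\eps$.
\end{lemma}
\begin{proof}
Let $q_k$ be the probability that $k$ random rows and $k$ random columns form an invertible matrix, so that $q_0=1$ and $q_K\le\eps^K$.
There is a smallest $k\le w$ with $q_{k+1}\le\eps q_k$, and it satisfies $q_k\ge\eps^k$.
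Adding a row $x$ and a column $y$ to an invertible matrix $M$ gives a matrix of determinant $\det M\cdot(f(x,y)-g(x,y))$.
Hence the skeleton of a random invertible $k\times k$ submatrix has expected distance at most $q_{k+1}/q_k\le\eps$ from $f$.

By Markov's inequality, $k$ random rows and columns define a skeleton at distance at most $2\eps$ with probability at least $\eps^w/2$.
So we try $\Oh(\eps^{-w}\log(1/\eps))$ random choices for each $k\le w$, estimate the distances up to $\eps$, and return the best skeleton.
\end{proof}

A union of sets of small defect may have large defect, but it remains close to having boundedly many rows.

\begin{lemma}
\label{lem:union}
Let $\eps\in(0,1/2]$ and $Y=Y_1\cup\dots\cup Y_m$, where $\defect(Y_s)\le\eps^K$ for every $s$.
Then there is a Boolean function $g$ at distance at most $2m\eps$ from $f$ such that $M_g(Y)$ has at most $2^{wm}$ distinct rows.
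\end{lemma}
\begin{proof}
Let $g_s$ be a skeleton for $Y_s$ at distance at most $\eps$ from $f$.
Its rows divide $\bits^{Y_s}$ into at most $2^w$ classes.
Choose a random representative in each class, independently for all classes and all $s$.
Let $\pi_s$ be the map on $\bits^V$ that replaces the $Y_s$-part of a point by the representative of its class. Then $g_s\circ\pi_s=g_s$.

Let $z^0$ be a random point and $z^s=\pi_s(z^{s-1})$.
Since $\pi_s$ is independent of $z^{s-1}$, induction shows that every $z^s$ is uniform.
Hence $f(z^{s-1})=g_s(z^{s-1})=g_s(z^s)=f(z^s)$, except with probability $2\eps$.
So for some choice of the representatives, $g=f\circ\pi_m\circ\dots\circ\pi_1$ is at distance at most $2m\eps$ from $f$.
The point $z^m$ agrees with $z^0$ outside $Y$.
Its $Y$-part is determined by the $m$ representatives that were written, and these depend only on $z^0|_Y$.
\end{proof}

\subsection{Generic rank}

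Let $R$ and $C$ be finite sets, $I$ a set of variables, and $h\colon R\times\bits^I\times C\to\mathbb{Q}$.
We extend $h$ multilinearly in the variables of $I$.
For disjoint $P_1,P_2\subseteq I$, consider the matrix of $h$ with rows $R\times\bits^{P_1}$ and columns $\bits^{P_2}\times C$, in which the remaining variables of $I$ are independent indeterminates.
We denote its rank by $\grk_h(P_1,P_2)$.
If $P_1\cup P_2=I$, this is the ordinary rank of a matrix of values of $h$.

Giving a variable an indeterminate value amounts to taking linear combinations of rows, or of columns.
Therefore $\grk_h$ does not decrease when $P_1$ or $P_2$ grows.
We also recall that substituting constants for indeterminates does not increase the rank of a matrix of polynomials.

\begin{lemma}
\label{lem:increment}
Let $I$ be the disjoint union of $I_1$ and $I_2$, either of which may be empty.
If $\grk_h(I_1,I_2)>\grk_h(\emptyset,\emptyset)$, then there are $P_1\subseteq I_1$ and $P_2\subseteq I_2$, each of size at most one, with $\grk_h(P_1,P_2)>\grk_h(\emptyset,\emptyset)$.
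\end{lemma}
\begin{proof}
Let $\rho=\grk_h(\emptyset,\emptyset)$ and suppose that no such sets exist.
Take two indeterminates $\xi_{i,0}$ and $\xi_{i,1}$ for each $i\in I$.
For $x\in\bits^{I_1}$ and $y\in\bits^{I_2}$, let $H[x,y]$ be the $R\times C$ matrix of $h$ in which each $i\in I_1$ has value $\xi_{i,x_i}$ and each $j\in I_2$ has value $\xi_{j,y_j}$.
Let $H$ be the block matrix formed by all $H[x,y]$.
It arises from the matrix defining $\grk_h(I_1,I_2)$ by multiplication on both sides with Kronecker products of an identity matrix and the invertible matrices
\[\begin{pmatrix}1-\xi_{i,0}&\xi_{i,0}\\1-\xi_{i,1}&\xi_{i,1}\end{pmatrix}\]
or their transposes. So $H$ has rank $\grk_h(I_1,I_2)$.

Call two assignments \emph{close} if they differ in at most one variable.
Every block has rank $\rho$.
If $x,x'$ are close and $y,y'$ are close, then the submatrix with block rows $x,x'$ and block columns $y,y'$ has rank at most $\grk_h(P_1,P_2)=\rho$, where $P_1$ and $P_2$ hold the variables in which they differ.

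Fix close $y,y'$ and consider the strip formed by these block columns.
In the strip, every block row has rank at least $\rho$, and two close block rows together have rank at most $\rho$, so they span the same space.
As the hypercube is connected, the whole strip has rank $\rho$.
Thus every block column of $H$ has rank $\rho$, and close block columns span the same space.
Using connectivity again, $H$ has rank $\rho$, a contradiction.
\end{proof}

\subsection{Large defect is caused by few variables}

Two operations on a sample for $Y$ will be used repeatedly.
To \emph{steer the rows} to $p$ with parameter $\eta$ is to run $\Steer$ on the point $p|_Y$ and the sets
\[E_a=\{x\in\bits^Y: f(x,y^b)=f(x^a,y^b)\text{ for all }b\in[K]\},\qquad a\in[K].\]
The operation \emph{succeeds} if the resulting subcube meets every $E_a$.
In that case we replace each $x^a$ by a point of $E_a$ in the subcube, found by enumeration. This leaves the matrix of the sample unchanged.
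Steering the columns is defined symmetrically and uses $p|_{\co Y}$.

The sets $E_a$ have width at most $w^K$ by Lemma~\ref{lem:basic}.
By Observation~\ref{obs:light}, each of them has density less than $\eta$ with probability at most $2^K\eta$.
So for a random sample and an independent random point $p$,
\begin{equation}
\label{eq:fail}
\Pr[\text{steering the rows fails}]\le(K2^K+1)\eta,
\end{equation}
and the same bound holds for steering the columns.

\begin{lemma}
\label{lem:local}
There is a constant $D_1=D_1(w)\ge1$ with the following property.
If $\eps\in(0,1/2]$ and $\defect(Y)\ge\eps$, then there is a nonempty $P\subseteq Y$ with $|P|\le K$ such that $\defect(Y')\ge(\eps/n)^{D_1}$ whenever $P\subseteq Y'\subseteq Y$.
\end{lemma}
\begin{proof}
Take a sample for $Y$ and steer its rows to a random point, with parameter $\eta=\eps/(2K2^K+2)$.
Let $Q\subseteq\bits^Y$ be the resulting subcube and $J$ its set of free variables.
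Define $h\colon\bits^J\times[K]\to\bits$ by letting $h(\cdot,b)$ be the restriction of $f(\cdot,y^b)$ to $Q$. Here the set $R$ has a single element.

By~\eqref{eq:fail}, with probability at least $\eps/2$ the sample is nonsingular and the steering succeeds, and then $\grk_h(J,\emptyset)=K$.
In this case we apply Lemma~\ref{lem:increment} at most $K$ times with $I_2=\emptyset$, each time making the chosen variable a part of the row index.
This gives $P\subseteq J$ with $|P|\le K$ and $\grk_h(P,\emptyset)=K$.
There are at most $(n+1)^K$ candidates for $P$. So for one fixed $P$, the event $\mathcal{E}$ that $P\subseteq J$ and $\grk_h(P,\emptyset)=K$ has probability at least $\eps/(2(n+1)^K)$.

Let $P\subseteq Y'\subseteq Y$, and let $g$ be a skeleton for $Y'$ at distance $\delta$ from $f$.
On the event $\mathcal{E}$ we have $\grk_h(J\cap Y',J\setminus Y')\ge K$.
This is the rank of a submatrix of $M_f(Y')$ whose entries are the values of $f$ on $Q\times\{y^1,\dots,y^K\}$.
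Since $M_g(Y')$ has rank less than $K$, the functions $f$ and $g$ differ somewhere on this set.
Condition on the sample and apply the first item of Lemma~\ref{lem:steer} to the sets $\{x:f(x,y^b)\ne g(x,y^b)\}$.
Each of them has expected density $\delta$, so $\Pr[\mathcal{E}]\le K\eta^{-D}\delta$.

Thus every skeleton for $Y'$ is at distance at least $\delta_0=\eps\eta^D/(2K(n+1)^K)$ from $f$.
By Lemma~\ref{lem:skeleton}, $\defect(Y')>(\delta_0/2)^K$, which is at least $(\eps/n)^{D_1}$ for a suitable $D_1$.
Finally, $P\ne\emptyset$ because $\defect(P)>0$.
\end{proof}

\subsection{Witnesses in small subcubes}

A \emph{one-sided witness} for $Y$ at $p\in\bits^V$ is a set $J\subseteq V$ together with rows $x^1,\dots,x^K\in\bits^Y$, such that the submatrix of $M_f(Y)$ with these rows and with the columns $Q(p,J)|_{\co Y}$ has rank $K$.
The witness is \emph{two-sided} if in addition $x^1,\dots,x^K\in Q(p,J)|_Y$.

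\begin{lemma}
\label{lem:witness}
There is a constant $D_2=D_2(w)\ge1$ such that the following holds for all $\alpha,\tau\in(0,1/2]$ and all $Y$ with $\defect(Y)\ge\alpha$.
\begin{enumerate}
\item There is a randomized procedure that, given a random $p$, returns a one-sided witness for $Y$ at $p$ with probability at least $1-\tau$.
\item If $Y$ is a union of at most $K$ sets of defect at most $(\alpha\tau)^{D_2}$, then there is such a procedure for two-sided witnesses.
\end{enumerate}
The procedures use only $Y,\alpha,\tau$ and queries to $f$. In every run, their running time and $2^{|J|}$ are at most $(n/(\alpha\tau))^{\Oh_w(1)}$.
\end{lemma}
\begin{proof}
Let $M=2^{2^{wK}}$ and
\[\eta=\frac{\alpha\tau}{4(K2^K+2KM+2)},\qquad\gamma=\frac{\alpha\tau\,\eta^{D+1}}{8K}.\]
Choose $D_2$, depending only on $w$, so that $(\alpha\tau)^{D_2}\le(\gamma/(2K))^K$.

Both procedures draw samples for $Y$ until one is nonsingular.
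They give up after $\lceil\alpha^{-1}\ln(2/\tau)\rceil$ attempts, which happens with probability at most $\tau/2$.
The first procedure then steers the columns to $p$.
The second steers the rows, and afterwards steers the columns of the updated sample.
All steering uses the parameter $\eta$.
The output consists of all free variables and the current rows. If the steering succeeds, it is a witness of the required kind.
After a failure we return $J=\emptyset$ and arbitrary rows.

Conditioning on nonsingularity multiplies probabilities by at most $1/\alpha$.
It is therefore enough to show that for an unconditioned sample, the steering fails with probability at most $\alpha\tau/2$.
For the first procedure this follows from~\eqref{eq:fail}.

For the second procedure, Lemma~\ref{lem:union} gives a Boolean function $g$ at distance at most $\gamma$ from $f$ such that $M_g(Y)$ has at most $2^{wK}$ distinct rows.
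Its columns thus divide $\bits^{\co Y}$ into at most $M$ classes.
Let $Q\subseteq\bits^Y$ be the subcube obtained by steering the rows, and let
\[Z=\{y\in\bits^{\co Y}: f(x,y)\ne g(x,y)\text{ for some }x\in Q\}.\]
We bound the probabilities of three bad events.
\begin{itemize}
\item Steering the rows fails. By~\eqref{eq:fail}, this has probability at most $(K2^K+1)\eta$.
\item The class of some $y^b$ has density less than $2\eta$. By Observation~\ref{obs:light}, this has probability at most $2KM\eta$.
\item Some $y^b$ lies in $Z$, or $\mu(Z)>\eta$.
Let $e(y)=\Pr_x[f(x,y)\ne g(x,y)]$, a function with mean at most $\gamma$.
Conditioned on the sample, each $y$ lies in $Z$ with probability at most $\eta^{-D}e(y)$, by the first item of Lemma~\ref{lem:steer}.
Hence both $\Pr[y^b\in Z]$ and $\Ex\,\mu(Z)$ are at most $\eta^{-D}\gamma$.
So this event has probability at most $(K+1/\eta)\eta^{-D}\gamma\le\alpha\tau/4$.
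\end{itemize}
Suppose that none of them occurs.
For every $x\in Q$ and every $y\notin Z$ in the class of $y^b$, we have
\[f(x,y)=g(x,y)=g(x,y^b)=f(x,y^b).\]
The updated rows lie in $Q$, so all $K$ sets used in steering the columns have density at least $\eta$.
They have width at most $w^K$.
These sets and the bad events are determined by the sample, by $p|_Y$, and by the coins of the first steering, so they are independent of $p|_{\co Y}$.
By Lemma~\ref{lem:steer}, steering the columns now fails with probability at most $\eta$.
The total failure probability is at most $(K2^K+2KM+2)\eta+\alpha\tau/4=\alpha\tau/2$.
\end{proof}

\section{Finding low-rank cuts}
\label{sec:cuts}

In this section we prove the following lemma. By Lemma~\ref{lem:skeleton}, it implies Theorem~\ref{thm:cut}.

\begin{lemma}
\label{lem:cut}
Given $\eps\in(0,1/2]$, one can find in time $(n/\eps)^{\Oh_w(1)}$, with probability at least $1-\eps$, a set $Y$ with $n/3\le|Y|\le2n/3$ and $\defect(Y)\le\eps^K$.
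\end{lemma}

We fix the parameters
\[\tau_\rho=(4n^2)^{-\rho},\qquad\tau=\tau_w/2,\qquad\alpha=\tfrac13(\eps^K/n)^{D_1},\qquad\beta=\tfrac12(\alpha\tau)^{D_2}.\]
Note that $\beta\le\alpha$.
In this section \emph{polynomial} means $(n/\eps)^{\Oh_w(1)}$.

The algorithm makes polynomially many estimates of defects and of success probabilities, each to inverse polynomial accuracy and with fresh randomness.
We take enough trials that all of them are accurate with probability at least $1-\eps$, and from now on we assume that they are.
The estimates inside $\Steer$ are not among these, as Lemma~\ref{lem:witness} already accounts for them.

\subsection{Certificates}

Let $A,B\subseteq V$ be disjoint, and let $\Sc$ be a randomized procedure that, given $p\in\bits^V$, returns sets $J\subseteq V$ and $R\subseteq\bits^A$.
A run of $\Sc$ defines a matrix with rows $R$ and columns $\bits^B$.
Its entries are the values of the multilinear extension of $f$, where a variable $i\notin A\cup B$ is an indeterminate if $i\in J$ and has value $p_i$ otherwise.
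The \emph{rank of the run} is the rank of this matrix.
We call $(A,B,\Sc)$ a \emph{certificate of order $\rho$} if $|B|\le\rho$ and, for a random $p$, the run has rank at least $\rho$ with probability at least $\tau_\rho$.

The \emph{trivial certificate} has order $0$ and $A=B=\emptyset$. Its procedure returns $J=\emptyset$ and the set $R$ containing the empty assignment.

\begin{observation}
\label{obs:sound}
If $(A,B,\Sc)$ is a certificate of order $\rho$ and $A\subseteq X\subseteq\co B$, then $M_f(X)$ has rank at least $\rho$.
\end{observation}
\begin{proof}
The matrix of any run arises from $M_f(X)$ by taking linear combinations of rows and of columns, and some run has rank at least $\rho$.
\end{proof}

\begin{lemma}
\label{lem:extend}
Let $(A,B,\Sc)$ be a certificate of order $\rho\le w$, and let $A\subseteq Y\subseteq\co B$.
\begin{enumerate}
\item If $\defect(Y)\ge\beta$, then one can find $j\in\co Y$ and a certificate $(Y,B\cup\{j\},\Sc')$ of order $\rho+1$.
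\item If $\defect(Y)\ge\alpha$ and $Y$ is a union of at most $K$ sets of defect at most $2\beta$, then one can find $i\in Y$, $j\in\co Y$, and a certificate $(A\cup\{i\},B\cup\{j\},\Sc')$ of order $\rho+1$.
\end{enumerate}
This takes polynomial time for certificates built from the trivial one by repeated use of this lemma.
\end{lemma}
\begin{proof}
We define a family of candidates for $\Sc'$, which all start in the same way.
Given $p$, they run $\Sc$ on $p$ to obtain $J$ and $R$.
On the same point $p$ they run a procedure of Lemma~\ref{lem:witness}: the one-sided procedure with parameters $\beta,\tau$ in the first case, and the two-sided procedure with parameters $\alpha,\tau$ in the second.
Let $J_0$ and $x^1,\dots,x^K$ be its output, and put $J'=J\cup J_0$ and $Q=Q(p,J')$.
Call the run \emph{good} if the run of $\Sc$ has rank at least $\rho$ and the witness is valid.
By the union bound, this has probability at least $\tau_\rho-\tau\ge\tau_\rho/2$.

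\emph{First case.}
There is a candidate for each $j\in\co Y$. It has the sets $Y$ and $B\cup\{j\}$, and it returns $J'$ and
\[R'=(R\times Q|_{Y\setminus A})\cup\{x^1,\dots,x^K\}.\]
Let $I=J'\setminus(Y\cup B)$, and let $h\colon R'\times\bits^I\times\bits^B\to\bits$ be $f$ with all other variables set as in $p$.
The matrix of the run of $\Sc$ arises from the matrix defining $\grk_h(\emptyset,\emptyset)$ by combining rows and substituting $p_i$ for the variables $i\in I\setminus J$.
So in a good run $\grk_h(\emptyset,\emptyset)\ge\rho$, while the witness gives $\grk_h(\emptyset,I)\ge K>\rho$.
Hence there is $P_2\subseteq I$ of size at most one with $\grk_h(\emptyset,P_2)>\rho$: either the empty set works, or Lemma~\ref{lem:increment} applies.
The run of every candidate $j$ with $P_2\subseteq\{j\}$ then has rank at least $\rho+1$.

\emph{Second case.}
Let $R_0=R\cup Q|_A$.
There is a candidate for each pair $i\in Y$, $j\in\co Y$. It has the sets $A\cup\{i\}$ and $B\cup\{j\}$, and it returns $J'$ and $R_0\times\bits^{\{i\}\setminus A}$.
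Let $I=J'\setminus(A\cup B)$, and let $h\colon R_0\times\bits^I\times\bits^B\to\bits$ be $f$ with all other variables set as in $p$.
In a good run, $\grk_h(\emptyset,\emptyset)\ge\rho$ as before.
The matrix defining $\grk_h(I\cap Y,I\setminus Y)$ contains all rows $Q|_Y$ and all columns $Q|_{\co Y}$ of $M_f(Y)$, so by the two-sided witness its rank is at least $K$.
As in the first case, Lemma~\ref{lem:increment} gives $P_1\subseteq I\cap Y$ and $P_2\subseteq I\setminus Y$ of size at most one with $\grk_h(P_1,P_2)>\rho$.
The run of every candidate $(i,j)$ with $P_1\subseteq\{i\}$ and $P_2\subseteq\{j\}$ then has rank at least $\rho+1$.

\emph{Choosing a candidate.}
Both $Y$ and $\co Y$ are nonempty because $\defect(Y)>0$.
So in either case, every good run has rank at least $\rho+1$ for one of at most $n^2$ candidates.
Some candidate therefore reaches this rank with probability at least $\tau_\rho/(2n^2)=2\tau_{\rho+1}$.
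We estimate these probabilities up to $\tau_{\rho+1}/2$ and choose the candidate with the largest estimate. It is a certificate of order $\rho+1$.

\emph{Running time.}
A procedure built by at most $K$ uses of the lemma calls at most $K$ witness procedures.
So its running time, $2^{|J|}$, and $|R|$ are polynomial.
The matrix of a run has at most $2^K$ columns, and each entry is a multilinear polynomial that can be computed with at most $2^{|J|}$ queries.
There are polynomially many minors of order $\rho+1$, each with at most $(K+1)^{|J|}$ monomials, so we can test the rank by expanding them.
\end{proof}

\subsection{The implication digraph}

We now describe how to \emph{process} a certificate $(A,B,\Sc)$ of order at most $w$.
We maintain a digraph $G$ on $V$, whose initial arcs are all pairs $(i,a)$ with $a\in A$ and $i\ne a$.
For $P\subseteq V$, let $\cl(P)$ be the set of vertices reachable from $P$ in $G$, including $P$ itself.
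Thus $\cl(P)=\bigcup_{i\in P}\cl(i)$, and $A\subseteq\cl(i)$ for every $i$.
A vertex $i$ is \emph{live} if $\cl(i)\cap B=\emptyset$.
We apply the following rules for as long as possible, giving priority to the first. Defects are estimated up to $\beta/2$.

\begin{description}
\item[Rule 1.] Suppose that $i$ is live and the estimated defect of $Y=\cl(i)$ is at least $3\beta/2$.
Apply the first item of Lemma~\ref{lem:extend} to $Y$, record the new certificate, and add the arc $(i,j)$.
\item[Rule 2.] Suppose that $P$ is a nonempty set of at most $K$ live vertices and the estimated defect of $Y=\cl(P)$ is at least $3\alpha/2$.
Apply the second item of Lemma~\ref{lem:extend} to $Y$, record the new certificate, and add the arc $(i,j)$ for the pair it returns.
\end{description}

The hypotheses of Lemma~\ref{lem:extend} hold in both rules. In Rule~2 this uses that Rule~1 does not apply, so that $\defect(\cl(i))\le2\beta$ for every live $i$.
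Each added arc leaves a set that no arc left before, so it is new.
Hence there are at most $n^2$ steps, and processing takes polynomial time.

\begin{proof}[Proof of Lemma~\ref{lem:cut}]
We process the trivial certificate and, recursively, every recorded certificate of order at most $w$.
These are at most $\sum_{\rho\le w}n^{2\rho}$ certificates, each with its own digraph.

\begin{claim}
\label{cl:good}
In the final digraph of any processed certificate, if $Y=\cl(S)$ for a set $S$ of live vertices, then $\defect(Y)<\eps^K$.
\end{claim}
\begin{proof}
Suppose not, and let $P\subseteq Y$ be the set given by Lemma~\ref{lem:local} with parameter $\eps^K$.
We have $P\subseteq\cl(P)\subseteq Y\subseteq\co B$.
So the vertices of $P$ are live and $\defect(\cl(P))\ge3\alpha$.
Then Rule~2 still applies, a contradiction.
\end{proof}

By Lemma~\ref{lem:basic} there is a set $X$ with $n/3\le|X|\le2n/3$ such that $M_f(X)$ has rank at most $w$.

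\begin{claim}
\label{cl:closed}
For some processed certificate $(A,B,\Sc)$, we have $X\cap B=\emptyset$ and no arc of the final digraph leaves $X$.
\end{claim}
\begin{proof}
Call a certificate \emph{compatible} if $A\subseteq X\subseteq\co B$.
The trivial certificate is compatible.
Among it and the recorded certificates, take a compatible one of maximum order.
By Observation~\ref{obs:sound} this order is at most $w$, so the certificate is processed.

No initial arc leaves $X$, since $A\subseteq X$.
Suppose that $(i,j)$ is the first added arc with $i\in X$ and $j\notin X$.
If it was added by Rule~1, then at that moment $Y=\cl(i)\subseteq X$, so the recorded certificate with the sets $Y$ and $B\cup\{j\}$ is compatible.
If it was added by Rule~2, then the recorded certificate with the sets $A\cup\{i\}$ and $B\cup\{j\}$ is compatible.
Both cases contradict the maximality of the order.
\end{proof}

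For each processed certificate, consider the sets $\cl(i)$ with $i$ live and $|\cl(i)|\le2n/3$.
For the certificate of Claim~\ref{cl:closed}, every $i\in X$ is live and has $\cl(i)\subseteq X$, so these sets cover at least $n/3$ variables.
Take any certificate for which they cover this many.
If one of the sets has size at least $n/3$, output it.
Otherwise add them one at a time until their union has size at least $n/3$, and output the union, which has size less than $2n/3$.
By Claim~\ref{cl:good}, the output has defect at most $\eps^K$.
\end{proof}

\section{Polynomial-time learning}
\label{sec:learning}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $S=2(2w)^{\log_{3/2}n}$ and $\eps_0=\eps/(4S)$.
The algorithm is recursive, and each call is given a restriction $f'$ of $f$.
By Lemma~\ref{lem:basic}, $f'$ has width at most $w$.
If $f'$ has one variable, we learn it exactly with two queries.

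Otherwise we apply Lemma~\ref{lem:cut} and then Lemma~\ref{lem:skeleton} to $f'$, both with parameter $\eps_0$.
We obtain a balanced set $Y$ and a skeleton $g$ at distance at most $4\eps_0$ from $f'$. It is given by rows $x^1,\dots,x^k$, columns $y^1,\dots,y^k$, and a matrix $M$, where $k\le w$.
We recursively learn the restrictions $f'(\cdot,y^b)$ and $f'(x^a,\cdot)$.
Let $u(x),v(y)\in\bits^k$ be the vectors of values of the resulting formulas.
We return the formula that accepts $(x,y)$ if and only if $u(x)^{\mathsf T}M^{-1}v(y)=1$.
This adds one gate of fan-in $2k$.

Both $Y$ and its complement hold at most two thirds of the variables of $f'$.
So the recursion has depth at most $\log_{3/2}n$ and makes at most $S=n^{\Oh(\log w)}$ calls.
This gives the bounds on the running time and on the formula.
All calls succeed with probability at least $1-2\eps_0S\ge1-\eps$.

The formula returned by a call is correct at $(x,y)$ whenever $g(x,y)=f'(x,y)$ and its $2k$ subformulas are correct.
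Its error is therefore at most $4\eps_0$ plus the sum of their errors.
By induction, the error of the final formula is at most $4\eps_0S=\eps$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tw}]
Both classes have bounded width, as explained in Section~\ref{sec:intro}.
So let $f$ have width at most $w$, and let $\nu$ be the product distribution with $\Pr[x_i=1]=q_i$.
Put $\eps'=\eps^2/4$ and $\ell=\lceil\log_2(n/\eps')\rceil$.
Let $\theta_i\colon\bits^\ell\to\bits$ accept the binary representations of the numbers below $\lfloor q_i2^\ell\rfloor$.
The map $\theta=(\theta_1,\dots,\theta_n)$ sends the uniform distribution on $\bits^{n\ell}$ to a product distribution $\nu'$ at total variation distance at most $\eps'$ from $\nu$.

Each $\theta_i$ has an ROBP of width three, which reads the bits starting from the most significant one.
Substituting the corresponding vtrees for the leaves of the vtree of $f$ shows that $f\circ\theta$ has width at most $\max(w,3)$.
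By Theorem~\ref{thm:main}, with probability at least $1-\eps'$ we find a formula $h'$ at distance at most $\eps'$ from $f\circ\theta$.

For each $i\in[n]$ and $b\in\bits$, independently choose a random $u_i^b\in\theta_i^{-1}(b)$, or an arbitrary string if this set is empty.
Output $h(x)=h'(u_1^{x_1},\dots,u_n^{x_n})$.
If $x$ is drawn from $\nu'$, then the argument of $h'$ is uniform and $\theta$ maps it to $x$.
So the expected error of $h$ under $\nu'$ is at most $\eps'$.
By Markov's inequality, this error exceeds $\eps/2$ with probability at most $\eps/2$.
Hence with probability at least $1-\eps$, the error under $\nu$ is at most $\eps/2+\eps'\le\eps$.
\end{proof}

\section{Conclusions}
\label{sec:concl}

We showed that under product distributions, membership queries suffice to learn functions of bounded width in polynomial time, with no information about the order or the tree.
Several questions remain.

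The exponent of the running time grows very quickly with $w$, mainly because the constant $c$ of Lemma~\ref{lem:variance} is small.
Is there an algorithm with running time $\Oh_w(1)\cdot(n/\eps)^{\Oh(1)}$?
It would have to avoid both the search over certificates and the enumeration of subcubes.

Our hypothesis is a formula that reads each variable many times, and different recursive calls may choose unrelated cuts.
We do not know how to output a hypothesis whose width is bounded by a function of $w$.

Finally, can ROBPs of polynomial width in an unknown order be learned under the uniform distribution in quasipolynomial time?
The majority function shows that steering has no direct analogue there, since typical points with value $0$ are at distance $\Theta(\sqrt n)$ from the accepted set.

\begin{thebibliography}{BDGT24}
\small

\bibitem[AHK93]{AHK93}
D.~Angluin, L.~Hellerstein, and M.~Karpinski. Learning read-once formulas with queries. \emph{J. ACM}, 40(1), 1993.

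\bibitem[Ang87]{Ang87}
D.~Angluin. Learning regular sets from queries and counterexamples. \emph{Inf. Comput.}, 75(2), 1987.

\bibitem[Bar89]{Bar89}
D.~A. Barrington. Bounded-width polynomial-size branching programs recognize exactly those languages in $\mathsf{NC}^1$. \emph{J. Comput. Syst. Sci.}, 38(1), 1989.

\bibitem[BBB+00]{BBB00}
A.~Beimel, F.~Bergadano, N.~H. Bshouty, E.~Kushilevitz, and S.~Varricchio. Learning functions represented as multiplicity automata. \emph{J. ACM}, 47(3), 2000.

\bibitem[BBTV97]{BBTV97}
F.~Bergadano, N.~H. Bshouty, C.~Tamon, and S.~Varricchio. On learning branching programs and small depth circuits. In \emph{EuroCOLT}, 1997.

\bibitem[BDGT24]{BDGT24}
V.~Bhargava, P.~Dutta, S.~Ghosh, and A.~Tengse. The complexity of order-finding for ROABPs. arXiv:2411.18981, 2024.

\bibitem[BHH95]{BHH95}
N.~H. Bshouty, T.~R. Hancock, and L.~Hellerstein. Learning Boolean read-once formulas over generalized bases. \emph{J. Comput. Syst. Sci.}, 50(3), 1995.

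\bibitem[BP22]{BP22}
M.~Boja\'nczyk and M.~Pilipczuk. Optimizing tree decompositions in MSO. \emph{Log. Methods Comput. Sci.}, 18(1), 2022.

\bibitem[BPP+25]{BPP25}
M.~Boja\'nczyk, M.~Pilipczuk, W.~Przybyszewski, M.~Soko{\l}owski, and G.~Stamoulis. Low rank MSO. arXiv preprint, 2025.

\bibitem[BS17]{BS17}
S.~Bova and S.~Szeider. Circuit treewidth, sentential decision, and query compilation. In \emph{PODS}, 2017. arXiv:1701.04626.

\bibitem[BTW98]{BTW98}
N.~H. Bshouty, C.~Tamon, and D.~K. Wilson. On learning width two branching programs. \emph{Inf. Process. Lett.}, 65(4), 1998.

\bibitem[CCM+26]{CCM26}
F.~Capelli, Y.~Choi, S.~Mengel, M.~Mu\~noz, and G.~Van den Broeck. A canonical generalization of OBDD. arXiv:2604.05537, 2026.

\bibitem[CHRT18]{CHRT18}
E.~Chattopadhyay, P.~Hatami, O.~Reingold, and A.~Tal. Improved pseudorandomness for unordered branching programs through local monotonicity. In \emph{STOC}, 2018.

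\bibitem[Dar11]{Dar11}
A.~Darwiche. SDD: A new canonical representation of propositional knowledge bases. In \emph{IJCAI}, 2011.

\bibitem[EKR95]{EKR95}
F.~Erg\"un, S.~R. Kumar, and R.~Rubinfeld. On learning bounded-width branching programs. In \emph{COLT}, 1995.

\bibitem[FK18]{FK18}
M.~A. Forbes and Z.~Kelley. Pseudorandom generators for read-once branching programs, in any order. In \emph{FOCS}, 2018.

\bibitem[GG95]{GG95}
R.~Gavald\`a and D.~Guijarro. Learning ordered binary decision diagrams. In \emph{ALT}, 1995.

\bibitem[GKM12]{GKM12}
P.~Gopalan, A.~R. Klivans, and R.~Meka. Learning functions of halfspaces using prefix covers. In \emph{COLT}, 2012.

\bibitem[GTZ97]{GTZ97}
S.~A. Goreinov, E.~E. Tyrtyshnikov, and N.~L. Zamarashkin. A theory of pseudoskeleton approximations. \emph{Linear Algebra Appl.}, 261, 1997.

\bibitem[IMR14]{IMR14}
R.~Impagliazzo, C.~Moore, and A.~Russell. An entropic proof of Chang's inequality. \emph{SIAM J. Discrete Math.}, 28(1), 2014.

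\bibitem[Kha93]{Kha93}
M.~Kharitonov. Cryptographic hardness of distribution-specific learning. In \emph{STOC}, 1993.

\bibitem[KM93]{KM93}
E.~Kushilevitz and Y.~Mansour. Learning decision trees using the Fourier spectrum. \emph{SIAM J. Comput.}, 22(6), 1993.

\bibitem[KS03]{KS03}
R.~Krauthgamer and O.~Sasson. Property testing of data dimensionality. In \emph{SODA}, 2003.

\bibitem[KS24]{KS24}
T.~Korhonen and M.~Soko{\l}owski. Almost-linear time parameterized algorithm for rankwidth via dynamic rankwidth. In \emph{STOC}, 2024. arXiv:2402.12364.

\bibitem[Nak00]{Nak00}
A.~Nakamura. Query learning of bounded-width OBDDs. \emph{Theor. Comput. Sci.}, 241(1--2), 2000.

\bibitem[OS26]{OS06x}
S.~Oum and M.~Soko{\l}owski. Polynomial-size encoding of all cuts of small value in integer-valued symmetric submodular functions. arXiv:2603.10710, 2026.

\bibitem[Sch94]{Sch94}
R.~E. Schapire. Learning probabilistic read-once formulas on product distributions. \emph{Mach. Learn.}, 14, 1994.

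\bibitem[She10]{She10}
I.~G. Shevtsova. An improvement of convergence rate estimates in the Lyapunov theorem. \emph{Dokl. Math.}, 82(3), 2010.

\bibitem[SVW17]{SVW17}
T.~Steinke, S.~Vadhan, and A.~Wan. Pseudorandomness and Fourier-growth bounds for width-3 branching programs. \emph{Theory Comput.}, 13, 2017.

\end{thebibliography}

\appendix

\section{Partitioning into pieces}
\label{app:pieces}

\begin{proof}[Proof of Lemma~\ref{lem:pieces}]
We may assume $|F|\ge2$.
Write $X_v$ for the cluster of a node $v$, so that $F=X_u$ or $F=X_u\setminus X_{u'}$.
We work in the subtree rooted at $u$. In the second case we remove the proper descendants of $u'$.

Visit the nodes from the leaves upwards.
Mark a node $v$ if more than $t$ elements of $F$ lie below $v$ but not below a previously marked node.
The elements counted at different marked nodes are different, so at most $|F|/t$ nodes are marked.
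No leaf is marked, because $t\ge1$.
Add $u$ and, if present, $u'$ to the marked nodes, and close the result under lowest common ancestors.
The resulting set $M$ contains no element of $F$, and $|M|\le2(|F|/t+2)\le6|F|/t$.

For each child $v$ of a node of $M$, let $F_v$ consist of the elements of $F$ below $v$ whose lowest ancestor in $M$ is the parent of $v$.
The nonempty sets $F_v$ partition $F$, and there are at most $2|M|\le12|F|/t$ of them.
If $F_v$ is nonempty, then $v\notin M$. So $v$ was not marked, and $|F_v|\le t$.
As $M$ is closed under lowest common ancestors, the subtree of $v$ either avoids $M$ or has a unique topmost node $v'$ of $M$.
Accordingly $F_v=X_v$ or $F_v=X_v\setminus X_{v'}$, so $F_v$ is a piece.
\end{proof}

\end{document}
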